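\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bS}{\boldsymbol S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\leak}{leak}
\DeclareMathOperator{\coll}{coll}

\title{Very few Steiner triple systems are non-resolvable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $n\equiv3\pmod 6$, we prove that the fraction of order-$n$ Steiner triple systems which cannot be decomposed into perfect matchings is $2^{-(1+o(1))n^2/6}$. Moreover, almost every such system is close to having a subsystem on half of its vertices.
\end{abstract}

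\section{Introduction}

In 1850 Kirkman asked for a week of daily walks for fifteen schoolgirls, in five rows of three, during which any two girls share a row exactly once. His puzzle has two layers: one must choose triples covering every pair once, and one must sort these triples into days. This paper is about how often the second step is impossible when the first is done at random.

A \emph{Steiner triple system} of order $n$, or STS$(n)$, is a family of triples from $[n]=\{1,\dots,n\}$ covering each pair of vertices exactly once. One exists precisely when $n\equiv1$ or $3\pmod6$. A \emph{matching} is a set of disjoint triples, and it is \emph{perfect} if it covers $[n]$. The system is \emph{resolvable} if it can be partitioned into perfect matchings. There must then be $(n-1)/2$ of these, and $n\equiv3\pmod6$.

Ray-Chaudhuri and Wilson~\cite{RW} constructed resolvable systems of all such orders. In the other direction, Bryant and Horsley~\cite{BH} found infinitely many such orders with a system that has no perfect matching, and Bryant, Colbourn, Horsley and Wanless~\cite{BCHW} constructed non-resolvable systems of every large such order. Weaker statements hold without exception. Every STS$(n)$ splits into $(1/2+o(1))n$ matchings, by a theorem of Pippenger and Spencer~\cite{PS}, and Montgomery~\cite{Mon} proved that for large $n$ some matching misses at most four vertices.

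For a uniformly random STS$(n)$ with $n\equiv3\pmod6$, Kwan~\cite{Kwa} showed that a perfect matching exists with probability $1-o(1)$, and Morris~\cite{Mor} found $\Omega(n)$ disjoint ones. Ferber and Kwan~\cite{FK} raised this to $(1/2-o(1))n$ and conjectured that almost all such systems are resolvable. The analogue for Latin squares was proved by Bowtell and Montgomery~\cite{BM}. The conjecture itself was proved very recently by Bao, Chen and Fan~\cite{BCF} and by Hou and Zhang~\cite{HZ}, who also count resolutions and treat other designs. Both theorems give resolvability with probability $1-o(1)$. Our main result determines the exponential order of the failure probability.

\begin{thm}\label{thm:main}
Let $n\equiv3\pmod6$ and let $\bS$ be a uniformly random STS$(n)$. Then
\[
\Pr(\bS\text{ is not resolvable})=2^{-(1+o(1))n^2/6}.
\]
Equivalently, there are $\big((1+o(1))n/(2e^2)\big)^{n^2/6}$ non-resolvable systems on $[n]$.
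\end{thm}

The number $2$ comes from parity. Given a vertex set $U$, call a triple \emph{odd} if it has an odd number of vertices in $U$. If $U\ne\emptyset$ and no triple is odd, then the complement of $U$ carries a subsystem of order $(n-1)/2$. Say that an STS$(n)$ is \emph{$\delta$-split} if some $U$ with $|U|=(1/2\pm\delta)n$ has at most $\delta n^2$ odd triples. A typical non-resolvable system looks like this.

\begin{thm}\label{thm:structure}
Fix $\delta>0$ and let $n\equiv3\pmod6$. All but an $e^{-\Omega(n^2)}$-fraction of the non-resolvable systems on $[n]$ are $\delta$-split.
\end{thm}

For $n\equiv1\pmod6$, the counterpart of a resolution is a partition into $(n-1)/2$ matchings that each miss one vertex, and one matching of $(n-1)/6$ triples. A system with such a partition is a \emph{Hanani triple system}. Our upper bound covers this case too, though here we do not claim that it is sharp.

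\begin{thm}\label{thm:hanani}
For $n\equiv1\pmod6$, a uniformly random STS$(n)$ is a Hanani triple system with probability at least $1-2^{-(1-o(1))n^2/6}$.
\end{thm}

Earlier work studies random systems by comparison with the triangle removal process. We instead prove a deterministic dichotomy, in terms of a random walk on pairs of vertices. If the walk mixes on more than half of all pairs, then the system is resolvable. If not, then a small sample of the system predicts one bit of information about almost every triple, and this makes the system rare. The walk is a close relative of the operator that Eberhard, Manners and Mrazovi\'c~\cite{EMM} use to define quasirandom Latin squares. Finding absorbers by cutting an auxiliary graph into expanders is an idea from~\cite{Mon}.

The papers~\cite{BCF,HZ} also contain deterministic criteria for resolvability, but these ask for gadgets of bounded size, while our walk provides gadgets of polylogarithmic size. We therefore prove a new criterion. Its outline (reserves, a fractional colouring, the nibble, and a final exchange of colours) is the same as in those papers. The exchange step adapts the modular generating sets and the splitting and cancelling operations of Keevash~\cite{KeeShort}; see also Delcourt and Postle~\cite{DP}.

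\subsection{Structure of the paper}

Section~\ref{sec:walk} introduces the walk and bounds the probability that it mixes badly. Section~\ref{sec:sufficient} states three key lemmas and deduces the theorems from them. Sections~\ref{sec:generators} and~\ref{sec:nibble} prepare two tools, which Section~\ref{sec:resolve} combines to prove the first key lemma. The other two are proved in Sections~\ref{sec:expansion} and~\ref{sec:lower}. Some open problems appear in Section~\ref{sec:concluding}.

\subsection{Notation}

Throughout, $n$ is large, $V=[n]$, $D=(n-1)/2$, and $S$ is an STS$(n)$, so each vertex lies in $D$ triples of $S$. A set of triples is \emph{$\Delta$-bounded} if no vertex is in more than $\Delta$ of them. We write $V(M)$ for the set of vertices covered by $M$, and $1_X$ for the indicator vector of $X$. The expression $a\pm b$ denotes a number within $b$ of $a$, and $\tO(f)$ means $O(f\log^{O(1)}n)$. Logarithms are natural.

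\section{Random Steiner triple systems via a walk on pairs}\label{sec:walk}

By results of Keevash~\cite{Kee} and of Linial and Luria~\cite{LL}, for $n\equiv1,3\pmod6$ the number of Steiner triple systems on $[n]$ is
\begin{equation}\label{eq:count}
\big((1+o(1))n/e^2\big)^{n^2/6}.
\end{equation}
Factors of $e^{o(n^2)}$, such as $n^{O(n)}$, can be absorbed into expressions of this form.

\begin{defn}[the pair walk]
For distinct $x,y\in V$, let $x\circ y$ be the third vertex of the triple of $S$ containing them, and put $x\circ x=x$. For each $w$ the map $u\mapsto w\circ u$ is an involution of $V$, so
\[
\sigma_w(u,u')=(w\circ u',\,w\circ u)
\]
is an involution of $V^2$. A step of the \emph{pair walk} applies $\sigma_w$ for a uniformly random $w$. Its transition matrix is the symmetric matrix $Q=\frac1n\sum_w\sigma_w$.
\end{defn}

\begin{defn}[stable partitions]
For a partition $\cP$ of $V^2$, let $\leak(\cP)$ be the probability that one step from a uniformly random pair leads to a different part. Thus
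\begin{equation}\label{eq:leak}
\leak(\cP)=1-\frac1{n^2}\sum_{P\in\cP}\langle1_P,Q1_P\rangle.
\end{equation}
We call $\cP$ \emph{stable} if $\leak(\cP)\le6/\log n$. Let $\coll(\cP)=\sum_{P\in\cP}(|P|/n^2)^2$ be the probability that two independent uniformly random pairs lie in the same part.
\end{defn}

For example, if $U\neq\emptyset$ has no odd triples, then sorting pairs by the parity of their number of coordinates in $U$ gives $\leak(\cP)=0$ and $\coll(\cP)=1/2+o(1)$. The next theorem is our only tool for bounding probabilities from above in a random system.

\begin{thm}\label{thm:rare}
Fix $\kappa\in(0,1]$. The probability that a uniformly random STS$(n)$ has a stable partition $\cP$ with $\coll(\cP)\le\kappa$ is at most $(\kappa+o(1))^{n^2/6}$.
\end{thm}

\subsection{An entropy lemma}

We need a version of the Linial--Luria bound~\cite{LL} with lists. The proof is theirs.

\begin{lem}\label{lem:entropy}
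Give each unordered pair $ab$ of distinct vertices a list $L_{ab}\subseteq V$. Suppose that the average list size is at most $d$, where $d=\Theta(n)$. Then at most $((1+o(1))d/e^2)^{n^2/6}$ systems satisfy $a\circ b\in L_{ab}$ for all pairs $ab$.
\end{lem}

\begin{proof}
Choose such a system uniformly at random. Give the pairs independent uniform times in $[0,1]$, and reveal their triples in decreasing order of time. Put $N_{ab}=1$ if the triple of $ab$ is already known when we reach $ab$. Otherwise let $N_{ab}$ count the $z\in L_{ab}\setminus\{a,b\}$ for which neither $az$ nor $bz$ lies in a known triple. By the chain rule, the entropy of the system is at most $\sum_{ab}\mathbb E\log N_{ab}$.

Condition on the system and on the time $t$ of $ab$. With probability $t^2$, the pair $ab$ comes first in its triple. Given this, each $z\in L_{ab}\setminus\{a,b,a\circ b\}$ is counted with probability $t^6$, because the triples of $az$ and $bz$ contain six further pairs. Two applications of Jensen's inequality bound the entropy by
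\[
\sum_{ab}\int_0^1t^2\log(1+|L_{ab}|t^6)\,dt\le\binom n2\int_0^1t^2\log(1+d\,t^6)\,dt=\frac13\binom n2\big(\log d-2+o(1)\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rare}]
Suppose that $S$ has such a partition. We describe short lists for $S$ using $o(n^2)$ bits.

Choose $w_1,\dots,w_m\in V$ independently and uniformly, where $m=\lceil\sqrt n\,\rceil$, and let $Q'=\frac1m\sum_i\sigma_{w_i}$ (this sampling is in the spirit of Alon and Roichman~\cite{AR}). The matrices $\sigma_{w_i}-Q$ are independent and symmetric, with mean zero and operator norm at most $2$. The matrix Hoeffding inequality~\cite[Theorem~1.3]{Tro} gives $\Pr(\|Q'-Q\|\ge t)\le2n^2e^{-mt^2/32}$. So we may fix the $w_i$ with $\|Q'-Q\|\le1/\log n$.

For every partition, replacing $Q$ with $Q'$ changes~\eqref{eq:leak} by at most $1/\log n$. Hence some partition $\cP'$ has $\coll(\cP')\le\kappa$ and has leak at most $7/\log n$ with respect to $Q'$. Take the first such $\cP'$ in a fixed ordering. It is determined by $Q'$, and $\leak(\cP')\le8/\log n$.

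Given $a'\in V$, define for $(a,b)\in V^2$ the list
\[
L(a,b)=\{z\in V:\ (a,a')\text{ and }(z\circ a',b)\text{ lie in the same part of }\cP'\}.
\]
Call $(a,b)$ a \emph{mistake} if $a\circ b\notin L(a,b)$. Let $s(a')$ be the average of $|L(a,b)|/n$, and let $\mu(a')$ be the fraction of pairs that are mistakes.

If $a,a',b,z$ are independent and uniform, then $(a,a',z\circ a',b)$ is uniform on $V^4$. So $s$ has average $\coll(\cP')\le\kappa$. If instead $z=a\circ b$, then $z$ is uniform and independent of $(a,a')$, and $(z\circ a',b)=\sigma_z(a,a')$. So $\mu$ has average $\leak(\cP')$. We can therefore fix $a'$ with
\[
s(a')+\mu(a')\sqrt{\log n}\le\kappa+8/\sqrt{\log n}.
\]
Put $L_{ab}=V$ if $(a,b)$ or $(b,a)$ is a mistake, and $L_{ab}=L(a,b)\cap L(b,a)$ otherwise. These lists have average size at most $(\kappa+o(1))n$, and $a\circ b\in L_{ab}$ always.

The lists are determined by the vertices $w\in\{w_1,\dots,w_m,a'\}$, their maps $u\mapsto w\circ u$, and the set of $O(n^2/\sqrt{\log n})$ mistakes. There are $e^{o(n^2)}$ possibilities for these data. Lemma~\ref{lem:entropy} and~\eqref{eq:count} finish the proof.
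\end{proof}

\section{Sufficient properties for resolvability}\label{sec:sufficient}

We will correct an approximate resolution by exchanging pieces of its matchings. The basic exchange is the following one, versions of which appear in~\cite{BM,BCF,HZ}.

\begin{defn}[switchers]
For distinct $x,y\in V$, an \emph{$(x,y)$-switcher} is a pair of matchings $M_x,M_y\subseteq S$ with no common triple, such that $V(M_x)=I\cup\{x\}$ and $V(M_y)=I\cup\{y\}$ for some $I\subseteq V\setminus\{x,y\}$. The vertices of $I$ are \emph{internal}.
\end{defn}

\begin{defn}
Distinct vertices $x,y$ are \emph{$L$-linked} if the following holds. For every set $F$ of at most $n/L$ vertices and every $(n/L)$-bounded $J\subseteq S$, there is an $(x,y)$-switcher in $S\setminus J$ with at most $L$ triples and no internal vertex in $F$. We call $S$ \emph{switchable} if every two vertices are $(\log^9n)$-linked.
\end{defn}

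Here are the three key lemmas. All of them are deterministic.

\begin{lem}\label{lem:resolve}
Let $n$ be large and let $S$ be switchable. If $n\equiv3\pmod6$ then $S$ is resolvable, and if $n\equiv1\pmod6$ then $S$ is a Hanani triple system.
\end{lem}

\begin{lem}\label{lem:dichotomy}
For every $\delta>0$ there is $\varepsilon\in(0,1/2)$ such that the following holds for large $n$. If $S$ is not switchable, then it has a stable partition $\cP$ with $\coll(\cP)\le1/2+1/\log n$. If in addition $S$ is not $\delta$-split, then $\coll(\cP)\le1/2-\varepsilon$.
\end{lem}

\begin{lem}\label{lem:lower}
For $n\equiv3\pmod6$, at least $\big((1-o(1))n/(2e^2)\big)^{n^2/6}$ systems on $[n]$ are not resolvable.
\end{lem}

\begin{proof}[Proof of Theorems~\ref{thm:main}, \ref{thm:structure} and~\ref{thm:hanani}]
Apply Lemma~\ref{lem:dichotomy} and Theorem~\ref{thm:rare}, with $\kappa>1/2$ arbitrarily close to $1/2$. It follows that $\bS$ fails to be switchable with probability at most $(1/2+o(1))^{n^2/6}$. By Lemma~\ref{lem:resolve}, this proves Theorem~\ref{thm:hanani} and the upper bound in Theorem~\ref{thm:main}. The lower bound follows from Lemma~\ref{lem:lower} and~\eqref{eq:count}. In the same way, $\bS$ is neither resolvable nor $\delta$-split with probability at most $(1/2-\varepsilon+o(1))^{n^2/6}$. Dividing by the lower bound gives Theorem~\ref{thm:structure}.
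\end{proof}

\section{Sparse generating sets}\label{sec:generators}

Let $C$ be a set of $D$ colours. A \emph{cell} is a pair $(v,c)\in V\times C$; it lies in \emph{row} $v$ and \emph{column} $c$. A set of cells is \emph{$\Delta$-bounded} if it has at most $\Delta$ cells in each row and column. A triple $B$ of colour $c$ \emph{covers} the cells of $B\times\{c\}$. The \emph{cover vector} of a colouring records how often each cell is covered. So a resolution is a colouring of $S$ that covers every cell exactly once.

We identify a cell with its unit vector, and also with an edge between $V$ and $C$. An integer vector on the edges of a bipartite multigraph with parts $V,C$ is \emph{balanced} if its entries sum to zero at each $v\in V$, and to a multiple of $3$ at each $c\in C$. Recolouring triples always changes the cover vector by a balanced vector. The next lemma builds every balanced correction on a sparse set of cells from one fixed supply of small pieces.

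\begin{lem}\label{lem:generators}
Let $X$ be a $\Delta$-bounded set of cells. There are a bipartite multigraph $\widetilde X\supseteq X$ with parts $V,C$ and maximum degree $\tO(\Delta)$, and a multiset $\cG$ of balanced vectors on its edges, with the following properties.
\begin{enumerate}
\item Each $g\in\cG$ has $\|g\|_1\le6$, and each edge is in the support of $\tO(1)$ members of $\cG$.
\item Each balanced $z\in\{-1,0,1\}^X$, extended by zero, is the sum of a sub-multiset of $\cG$.
\end{enumerate}
\end{lem}

\begin{proof}
We first find a cycle basis that uses no edge too often, by an argument of Freedman and Hastings~\cite{FH}. Start with the graph $X$ and repeat the following until no edges remain. Delete vertices of degree at most one for as long as possible. If anything is left, then either some component is a cycle, or suppressing the vertices of degree two gives a multigraph of minimum degree at least three, which has girth $O(\log n)$. In both cases some cycle is a union of at most $\ell=O(\log n)$ edge-disjoint paths whose inner vertices have degree two. Record this cycle, and delete the edges of one of these paths, chosen uniformly at random.

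Whenever an edge is on the cycle being recorded, it is deleted with probability at least $1/\ell$. So it is on more than $K=\lceil3\ell\log n\rceil$ recorded cycles with probability at most $n^{-3}$. Fix an outcome in which this happens for no edge. Let $g_i$ be a vector alternating between $1$ and $-1$ around the $i$th recorded cycle.

Let $z$ be as in (2). Modulo $3$, it sums to zero at every vertex of the graph. Any vector with this property vanishes on pendant edges, and alternates in sign along paths whose inner vertices have degree two. So we can follow the process, at each step subtracting a multiple of $g_i$ to clear the deleted path modulo $3$. This gives
\[
z=\sum_ia_ig_i+3z',\qquad a_i\in\{0,1,2\},
\]
where $z'$ is an integer vector on $X$ with zero row sums and $\|z'\|_\infty\le K$.

For each recorded cycle $u_1\dots u_{2k}$, add new edges $u_ju_{2k+1-j}$ for $2\le j\le k-1$, parallel to existing edges if necessary. This defines $\widetilde X$, which has maximum degree at most $(K+1)\Delta$. The new edges cut the cycle into $4$-cycles, and $g_i$ is a sum of alternating $\pm1$ vectors, one on each of these. Put two copies of each such vector into $\cG$. This accounts for $\sum_ia_ig_i$.

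To account for $3z'$, list the cells of $X$ in a given nonempty row as $(e_i)_{i\in\mathbb Z_k}$. Consider the arcs $i\to i+2^j$ with $1\le2^j<k$, and for each arc put $2K$ copies of $3(e_i-e_{i+2^j})$ into $\cG$. Let $I\subseteq\mathbb Z_k$. For each $0\le t<k$, the binary expansion of $t$ shows that at least $|(I+t)\setminus I|$ arcs leave $I$. Averaging over $t$, at least $|I|(k-|I|)/k\ge\frac12\min(|I|,k-|I|)$ arcs leave $I$. On the other hand, $|\sum_{i\in I}z'(e_i)|\le K\min(|I|,k-|I|)$. By the max-flow min-cut theorem, there is an integer flow of at most $2K$ on each arc with net outflow $z'(e_i)$ at each $i$. It expresses this row of $3z'$ using our vectors. Doing this in every row proves (2), and (1) holds by construction.
\end{proof}

\section{Almost-complete colourings}\label{sec:nibble}

The next lemma says that after setting aside some triples and cells, we can colour almost everything else, with an error that does not depend on how much was set aside. It is essentially contained in~\cite[Section~2]{BCF}, and we include a short proof. Put $\rho=n^{-1/2000}$.

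\begin{lem}\label{lem:nibble}
Let $J\subseteq S$ and $Z\subseteq V\times C$ be $o(n)$-bounded. Suppose that for each $v$, the number of triples of $J$ containing $v$ equals the number of cells of $Z$ in row $v$. Then some subset of $S\setminus J$ has a colouring that covers no cell of $Z$ and no cell twice, such that the uncovered cells outside $Z$ and the uncoloured triples outside $J$ are both $\rho n$-bounded.
\end{lem}

We use the following theorem of Ehard, Glock and Joos~\cite[Theorem~1.2]{EGJ}.

\begin{thm}\label{thm:EGJ}
Fix $\beta\in(0,1)$ and $k\ge2$, let $\xi=\beta/(50k^2)$, and let $\Delta$ be large. Let $H$ be a $k$-uniform hypergraph with maximum degree at most $\Delta$, maximum codegree at most $\Delta^{1-\beta}$, and at most $\exp(\Delta^{\xi^2})$ edges. Consider at most $\exp(\Delta^{\xi^2})$ functions $\omega:E(H)\to\mathbb R_{\ge0}$, each with total weight $\omega(E(H))\ge\Delta^{1+\beta}\max\omega$. Then $H$ has a matching $M$ with $\omega(M)=(1\pm\Delta^{-\xi})\omega(E(H))/\Delta$ for all these $\omega$.
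\end{thm}

\begin{proof}[Proof of Lemma~\ref{lem:nibble}]
Let $J$ and $Z$ be $\eta n$-bounded, with $\eta=o(1)$. Call $(B,c)\in S\times C$ \emph{allowed} if $B\notin J$ and $B\times\{c\}$ avoids $Z$. For a real function $\phi$ on $S\times C$, its \emph{total} at a triple $B$ is $\sum_c\phi(B,c)$, and its total at a cell $(v,c)$ is $\sum_{B\ni v}\phi(B,c)$. We first find weights on the allowed pairs with total $1$ at every triple outside $J$ and every cell outside $Z$. This takes two linear operators.

For a vector $r$ on the cells with zero row sums, put
\[
(Tr)(B,c)=\frac1D\sum_{v\in B}r(v,c)-\frac1{D(D-1)}\sum_{v\notin B}r(v,c).
\]
Since each pair is in exactly one triple, $Tr$ has total $r(v,c)$ at each cell $(v,c)$. It has total zero at each triple, and $\|Tr\|_\infty\le5\|r\|_\infty/D$.

Next, obtain $\Pi\phi$ from $\phi$ by discarding the weights of triples in $J$, and by moving the weight of each other triple's non-allowed colours evenly onto its allowed colours. This preserves the totals at triples outside $J$. Such a triple has at most $3\eta n$ non-allowed colours, and a cell outside $Z$ is covered by at most $2\eta n$ non-allowed pairs. So $\Pi$ changes each allowed weight by $O(\eta)\|\phi\|_\infty$, and the total at each cell outside $Z$ by $O(\eta n)\|\phi\|_\infty$.

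Let $\phi_0$ be the image under $\Pi$ of the constant $1/D$. Given $\phi_i$ with total $1$ at all triples outside $J$, let $r_i$ be zero on $Z$, and be $1$ minus the total of $\phi_i$ at every other cell. The hypothesis on $J$ and $Z$ gives $r_i$ zero row sums. Put $\phi_{i+1}=\phi_i+\Pi Tr_i$. Then $\|r_0\|_\infty=O(\eta)$ and $\|r_{i+1}\|_\infty=O(\eta)\|r_i\|_\infty$. So the $\phi_i$ converge to a function $\phi$ with the required totals, equal to $(1+o(1))/D$ on each allowed pair.

Form a $4$-uniform hypergraph on the triples outside $J$ and the cells outside $Z$. For each allowed $(B,c)$, include the edge $\{B\}\cup(B\times\{c\})$ independently with probability $D\phi(B,c)/2$. All codegrees are at most $1$, and by the Chernoff bound we may assume that all degrees are $D/2\pm n^{2/3}$. Apply Theorem~\ref{thm:EGJ} with $\beta=1/2$ and $\Delta=D/2+n^{2/3}$, using for each row and column the function that counts an edge's cells there. The resulting matching is a colouring that misses $O(n^{1-1/1600})$ cells outside $Z$ in each row and column. Finally, the number of uncoloured triples outside $J$ at $v$ equals the number of missed cells in row $v$.
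\end{proof}

\section{Resolving switchable systems}\label{sec:resolve}

We now prove Lemma~\ref{lem:resolve}. Throughout this section $S$ is switchable and $p=n^{-1/10^5}$, so that $\sqrt\rho=o(p^6)$.

\subsection{Absorbers}

Our absorber is a set of triples that can be recoloured to make any balanced change within a prescribed set of cells.

\begin{lem}\label{lem:absorber}
Let $X^-,X^+,Z$ be disjoint $O(pn)$-bounded sets of cells, let $X=X^-\cup X^+$, and let $R\subseteq S$ be $O(pn)$-bounded. Then there are $A\subseteq S\setminus R$ and an $\tO(pn)$-bounded set of cells $Y$, disjoint from $X\cup Z$, with the following property. Whenever $X'\subseteq X$ and $1_{X'}-1_{X^-}$ is balanced, $A$ has a colouring with cover vector $1_{X'\cup Y}$.
\end{lem}

\begin{proof}
Take $\widetilde X$ and $\cG$ from Lemma~\ref{lem:generators}. We build $A$, together with a \emph{default colouring}, in five greedy rounds. Round~1 replaces $\cG$ with a family of vectors that can be combined without conflicts. Rounds~2--5 realise each of these vectors by a recolouring. First we explain why the greedy choices are always possible.

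\medskip\noindent\textbf{Bookkeeping.}
Each round consists of $\tO(pn^2)$ tasks. A task is handed $O(1)$ vertices and colours, selects $\tO(1)$ others, and \emph{reserves} $\tO(1)$ cells and triples formed from these. A cell or triple is \emph{fresh} if it is not in $X$, $Z$ or $R$ and is not yet reserved. Everything that we require to be fresh is reserved at once.

The \emph{load} of a vertex or colour is the number of tasks so far that were handed it or selected it. We never select one of the $n/(2\log^9n)$ most loaded vertices, and likewise for colours. The total load is $\tO(pn^2)$, so anything selected has load $\tO(pn)$ at that moment. What a task is handed always comes from edges of $\widetilde X$ or tasks of earlier rounds, and each edge or task hands on its vertices and colours $\tO(1)$ times. By induction over the five rounds, all loads stay $\tO(pn)$. Hence the non-fresh cells and triples are always $\tO(pn)$-bounded. As $\tO(pn)=o(n/\log^9n)$, we can make each of the following choices, even while avoiding $\tO(1)$ further vertices and colours.
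\begin{itemize}
\item A colour forming fresh cells with $O(1)$ given vertices, or a vertex forming fresh cells with $O(1)$ given colours.
\item A fresh triple through a given vertex, whose other two vertices form fresh cells with $O(1)$ given colours. (Each unsuitable vertex rules out only one of the $D$ candidates.)
\item For given $x\ne y$, an $(x,y)$-switcher made of at most $\log^9n$ fresh triples, whose internal vertices form fresh cells with two given colours. (This is where we use switchability.)
\end{itemize}

\noindent\textbf{Round 1: proxies and moves.}
For each $g\in\cG$ and edge $e$, create $|g(e)|$ \emph{occurrences} of $e$ in $g$, each carrying the sign of $g(e)$. For each occurrence $o$, of an edge with ends $v$ and $c$, choose a vertex $x\neq v$ and a colour $d\ne c$ such that the three cells in
\[
P_o=(x,c)+(v,d)-(x,d)
\]
are fresh. We call these \emph{proxy cells}. The vector $P_o$ has the same row and column sums as the single cell $(v,c)$. Define the following \emph{moves}:
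\begin{enumerate}
\item[(a)] $\sum_o\operatorname{sign}(o)P_o$ for each $g\in\cG$, the sum being over the occurrences in $g$;
\item[(b)] $P_{o'}-P_o$ for each positive occurrence $o$ and negative occurrence $o'$ of the same edge;
\item[(c)] $e-P_o$ for each positive occurrence $o$ of an edge $e\in X^+$, and $P_o-e$ for each negative occurrence $o$ of an edge $e\in X^-$.
\end{enumerate}
Each move is a balanced $\{-1,0,1\}$-vector on at most $18$ cells, and each cell is in $\tO(1)$ moves. The \emph{sources} of a move are the cells where it equals $-1$. Each source is a proxy cell or lies in $X^-$. We claim that
\begin{equation}\label{eq:moves}
\text{each balanced }z=1_{X'}-1_{X^-}\text{ is a sum of moves, no two with a common source.}
\end{equation}
Indeed, write $z$ as the sum of a sub-multiset $\cG'\subseteq\cG$, and take the moves of type (a) for $\cG'$. Within $\cG'$, the number of positive occurrences of an edge $e$ minus the number of negative ones is $z(e)$. Pair them off, and take the corresponding moves of type (b). One occurrence is left over if $z(e)=1$, in which case $e\in X^+$, or if $z(e)=-1$, in which case $e\in X^-$. For it, take the move of type (c). Now each $P_o$ that appears does so exactly twice, with opposite signs. This proves~\eqref{eq:moves}.

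\medskip\noindent\textbf{Round 2: entry triples.}
For each cell $(v,c)$ that is a proxy cell or lies in $X^-$, choose a fresh \emph{entry triple} $\{v,a,b\}$ with $(a,c)$ and $(b,c)$ fresh. Its default colour is $c$. We make the pairs $\{a,b\}$ disjoint for any two cells that appear in a common move. As in~\cite{BCF}, one entry triple will serve all the moves with source $(v,c)$.

\medskip\noindent\textbf{Round 3: exit triples.}
Write $[v:c\to d]=(v,d)-(v,c)$, and call this a \emph{transfer} with \emph{origin} $(v,c)$. Each move $m$ has zero row sums, so $m=\sum_i[v_i:c_i\to d_i]$, where the $(v_i,c_i)$ are its distinct sources. Let $E_i$ be the entry triple of $(v_i,c_i)$. For each $i$, choose a colour $f_i$ such that the cells of $E_i\times\{f_i\}$ are fresh. Then choose a fresh \emph{exit triple} $E_i'\ni v_i$ such that the cells of $(E_i'\setminus\{v_i\})\times\{f_i,d_i\}$ are fresh. Its default colour is $f_i$. We keep all the pairs $E_i\setminus\{v_i\}$ and $E_i'\setminus\{v_i\}$ for this move disjoint.

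Recolouring every $E_i$ with $f_i$ and every $E_i'$ with $d_i$ changes the cover vector by $m-h$, where
\[
h=\sum_i\bigg(\sum_{u\in E_i\setminus\{v_i\}}[u:f_i\to c_i]+\sum_{u\in E_i'\setminus\{v_i\}}[u:d_i\to f_i]\bigg).
\]
Since $m$ and $m-h$ are balanced, so is $h$. It remains to realise $h$. What we have gained is that the transfers in $h$ involve distinct vertices, and their origins are reserved for this move alone.

\medskip\noindent\textbf{Round 4: hubs.}
For each move, choose a \emph{hub} colour $f$ forming fresh cells with all the vertices in $h$. Replace each transfer $[u:c\to d]$ of $h$ with $[u:c\to f]$ and $[u:f\to d]$, obtaining a list of transfers. As $h$ is balanced, for each $c\ne f$ the numbers of listed transfers from $c$ to $f$ and from $f$ to $c$ agree modulo $3$.

We make these numbers equal. While there are more transfers from $c$ to $f$, choose a fresh \emph{dummy triple} $B$ such that the cells of $B\times\{c,f\}$ are fresh. Give it default colour $c$ and \emph{second colour} $f$, and add the transfers $[u:f\to c]$ for $u\in B$ to the list. Treat an excess in the other direction symmetrically. Now $h$ is the sum of the listed transfers and the effect of giving the dummy triples their second colours.

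\medskip\noindent\textbf{Round 5: switchers.}
Split each list into pairs $[x:c\to f]$, $[y:f\to c]$. In each pair $x\ne y$. Choose an $(x,y)$-switcher made of fresh triples, whose internal vertices form fresh cells with $c$ and $f$. Give $M_x$ default colour $c$, and $M_y$ default colour $f$. The switcher then covers the two origins and these internal cells. Exchanging its two colours changes the cover vector by the sum of the two transfers.

\medskip\noindent\textbf{Conclusion.}
Let $A$ and $Y$ be the sets of reserved triples and reserved cells. In the default colouring, the entry triples cover $X^-$ and the cells reserved in rounds 1 and 2. Each cell reserved in rounds 3 and 4 is either covered by one exit or dummy triple, or is the origin of one listed transfer, and not both. The switchers cover these origins and the cells of round 5. So the default cover vector is $1_{X^-\cup Y}$.

To \emph{perform} a move, recolour its entry and exit triples as in round 3, give its dummy triples their second colours, and exchange the colours in its switchers. This adds the move to the cover vector. Moves with no common source recolour disjoint sets of triples. Performing the moves given by~\eqref{eq:moves} therefore produces the cover vector $1_{X'\cup Y}$.
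\end{proof}

\subsection{Proof of Lemma~\ref{lem:resolve}}

If $n\equiv3\pmod6$, let $J_0=Z_0=\emptyset$. If $n\equiv1\pmod6$, let $J_0$ be a matching of $D/3$ triples. One exists because a maximal matching meets all $D$ triples through an uncovered vertex, and so covers at least $D$ vertices. In this case let $Z_0\subseteq V\times C$ be the graph of a bijection $V(J_0)\to C$. In both cases it suffices to colour $S\setminus J_0$ so as to cover exactly the cells outside $Z_0$, once each.

\medskip\noindent\textbf{Reserves.}
Independently put each cell outside $Z_0$ into $X^-$ with probability $p$, into $X^*$ with probability $p$, and otherwise into neither. Put each triple of $S\setminus J_0$ into $R$ independently with probability $p^4$. By the Chernoff bound, we can fix an outcome in which:
\begin{enumerate}
\item[(i)] $X^-\cup X^*$ is $3pn$-bounded and $R$ is $p^4n$-bounded;
\item[(ii)] each $B\in S$ has at least $p^3n/3$ colours $c$ with $B\times\{c\}\subseteq X^-$, and likewise for $X^*$;
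\item[(iii)] for each cell $(v,c)$, at least $p^6n/3$ triples $\{v,a,b\}\in R$ have $(a,c),(b,c)\in X^-$.
\end{enumerate}
By (i) and (ii), we can greedily colour $R$ so that it covers only cells of $X^*$, and none twice. Let $X^+$ be the set of covered cells and let $X=X^-\cup X^+$. Apply Lemma~\ref{lem:absorber} to $X^-,X^+,Z_0$ and $R\cup J_0$, obtaining $A$ and $Y$.

The set $A$ has a colouring with cover vector $1_{X^-\cup Y}$, so $J=J_0\cup R\cup A$ and $Z=Z_0\cup X\cup Y$ satisfy the hypothesis of Lemma~\ref{lem:nibble}. Apply that lemma. It leaves $\rho n$-bounded sets of \emph{leftover cells} outside $Z$ and \emph{leftover triples} outside $J$.

\medskip\noindent\textbf{The leftovers.}
For each leftover cell $(v,c)$ in turn, choose a triple $\{v,a,b\}$ as in (iii) and recolour it with $c$. We require that it was not chosen before, that $(a,c)$ and $(b,c)$ are still uncovered, and that $a$ and $b$ each lie in fewer than $\sqrt\rho\,n$ triples chosen so far. The last rule keeps the chosen triples $2\sqrt\rho\,n$-bounded. At most $\rho n^2$ triples are ever chosen, so the three rules exclude at most $2\sqrt\rho\,n$, $2\rho n$ and $3\sqrt\rho\,n$ candidates respectively. This is fewer than $p^6n/3$ in total, so a choice exists.

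Next, give each leftover triple $B$ in turn a colour $c$ such that $B\times\{c\}$ consists of uncovered cells of $X^-$. This is possible by (ii), since only $O(\sqrt\rho\,n)$ cells of $X^-$ in each row are ever covered.

\medskip\noindent\textbf{Absorption.}
We have now coloured $S\setminus(J_0\cup A)$. No cell is covered twice, and the set of uncovered cells is $Z_0\cup Y\cup X'$ for some $X'\subseteq X$. Counting the triples at a vertex $v$ shows that row $v$ has as many cells of $Y\cup X'$ as $A$ has triples at $v$. The same is true of $Y\cup X^-$. In each column, the number of cells outside $Z_0$ and the number of covered cells are multiples of $3$, and hence so is the number of cells of $Y\cup X'$. Again the same is true of $Y\cup X^-$. So $1_{X'}-1_{X^-}$ is balanced, and Lemma~\ref{lem:absorber} gives a colouring of $A$ that covers exactly $Y\cup X'$. \qed

\section{Switchability from expansion}\label{sec:expansion}

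In this section we prove Lemma~\ref{lem:dichotomy}. Call $\cC\subseteq V^2$ an \emph{expander} if
\[
\langle1_P,Q1_{\cC\setminus P}\rangle\ge|P|/\log^2n\qquad\text{for all }P\subseteq\cC\text{ with }|P|\le|\cC|/2.
\]

\begin{lem}\label{lem:decomposition}
Every STS$(n)$ has a stable partition into expanders.
\end{lem}

\begin{proof}
Start with the single part $V^2$. While some part $\cC$ has a subset $P$ violating the condition, split it into $P$ and $\cC\setminus P$. This increases $n^2\leak(\cP)$ by at most $2|P|/\log^2n$. Each pair lies in the smaller side $P$ at most $\log_2(n^2)$ times, so the final leak is at most $2\log_2(n^2)/\log^2n\le6/\log n$.
\end{proof}

\subsection{Connecting pairs within an expander}

A path of the pair walk with no repeated vertex gives two matchings whose vertex sets differ only at the ends. Inside an expander such paths exist robustly.

\begin{lem}\label{lem:bridge}
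Let $(u,u')$ and $(v,v')$ lie in an expander $\cC$, with $u,u',v,v'$ distinct. Let $F$ be a set of at most $n/\log^7n$ vertices, and let $J\subseteq S$ be $(n/\log^7n)$-bounded. Then there are matchings $M,M'\subseteq S\setminus J$ of size $O(\log^6n)$ with no common triple, and a set $I$ disjoint from $F\cup\{u,u',v,v'\}$, such that
\[
V(M)=I\cup\{u,v'\},\qquad V(M')=I\cup\{u',v\}.
\]
\end{lem}

\begin{proof}
Consider the following walk on $\cC$. At a pair $q$, toss a fair coin and choose $w\in V$ uniformly. If the coin shows heads and $\sigma_w(q)\in\cC$, move to $\sigma_w(q)$; such a step is \emph{active}, with \emph{label} $w$. Otherwise stay at $q$. The transition matrix $K$ is symmetric, has diagonal entries at least $1/2$, and has conductance $\Phi\ge1/(2\log^2n)$. The Sinclair--Jerrum bound~\cite{SJ} gives $\big||\cC|K^t(q,q')-1\big|\le|\cC|(1-\Phi^2/2)^t$. So, with $T=\lceil\log^6n\rceil$,
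\begin{equation}\label{eq:mix}
K^t(q,q')=(1+o(1))/|\cC|\qquad\text{for all }q,q'\in\cC\text{ and }t\ge T.
\end{equation}

A \emph{trajectory} records the starting pair, which steps are active, and their labels. Its \emph{vertex list} consists of the coordinates of the starting pair and, for each active step, the label and the coordinates of the new pair. An active step from $(s,s')$ to $(t,t')$ with label $w$ \emph{uses} the sets $\{s,w,t'\}$ and $\{s',w,t\}$, which are triples of $S$ if $w\notin\{s,s'\}$. As each $\sigma_w$ is an involution, reversing a trajectory preserves its probability, the sets it uses, and its vertex list up to order. A trajectory is \emph{clean} if its list has no repetitions, no entry other than the two starting coordinates is in $F$, and it uses no triple of $J$.

Suppose the walk is at $(s,s')$ with $s\ne s'$. Each of $w$, $w\circ s$, $w\circ s'$ is uniform, and these three vertices are distinct unless $w\in\{s,s'\}$. At most $4n/\log^7n$ labels would use a triple of $J$. Hence a walk of $2T$ steps from $(u,u')$ or from $(v,v')$ is clean with probability $1-O(T/\log^7n+T^2/n)=1-o(1)$. Similarly, independent walks of $T$ steps from these two pairs have disjoint lists with probability $1-O(T^2/n)$.

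Now take a walk of $3T$ steps from $(u,u')$, conditioned to end at $(v,v')$. Consider
\begin{enumerate}
\item its first $2T$ steps;
\item its last $2T$ steps, reversed;
\item its first $T$ steps, together with its last $T$ steps reversed.
\end{enumerate}
Compare these with the unconditioned walks of the previous paragraph. In each case $T$ consecutive steps are omitted, so the probability of an outcome is multiplied by a ratio of the form $K^T(q,q')/K^{3T}((u,u'),(v,v'))$. By~\eqref{eq:mix} this is at most $2$. So with probability $1-o(1)$, the trajectories in (1) and (2) are clean and the two in (3) have disjoint lists.

Fix such an outcome. The full vertex list has no repetitions, its entries other than $u,u',v,v'$ form a set $I$ avoiding $F$, and no triple of $J$ is used. Let $M$ consist of the triples $\{s,w,t'\}$ of the active steps, and let $M'$ consist of the triples $\{s',w,t\}$.
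\end{proof}

\subsection{Passing density one half}

\begin{lem}\label{lem:half}
Let $\Gamma\subseteq V^2$ be either an expander or the set of all $(\log^8n)$-linked pairs. If $|\Gamma|\ge(1/2+1/\log n)n^2$, then $S$ is switchable.
\end{lem}

\begin{proof}
Let $x,y,F,J$ be as in the definition of $(\log^9n)$-linked. For $(a,a')\in V^2$ put $b=x\circ a$ and $b'=y\circ a'$. The map $(a,a')\mapsto(b',b)$ is a bijection of $V^2$, so for at least $2n^2/\log n$ choices both pairs are in $\Gamma$. Discard the $O(n^2/\log^9n)$ choices for which $x,y,a,a',b,b'$ are not distinct, or one of $a,a',b,b'$ is in $F$, or one of $\{x,a,b\}$ and $\{y,a',b'\}$ is in $J$. Fix a remaining choice.

There are matchings $M,M'\subseteq S\setminus J$ of size $O(\log^8n)$, with no common triple, such that $V(M)=I\cup\{a,b\}$ and $V(M')=I\cup\{a',b'\}$, where $I$ avoids $F$ and our six vertices. If $\Gamma$ is an expander, this is Lemma~\ref{lem:bridge}. Otherwise, take an $(a,a')$-switcher and then a $(b,b')$-switcher vertex-disjoint from it. Now $M'\cup\{\{x,a,b\}\}$ and $M\cup\{\{y,a',b'\}\}$ form the required $(x,y)$-switcher.
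\end{proof}

\subsection{Proof of Lemma~\ref{lem:dichotomy}}

Suppose $S$ is not switchable. Let $\cP$ be given by Lemma~\ref{lem:decomposition}, with parts $\cC_1,\cC_2,\dots$ of sizes $\theta_1n^2\ge\theta_2n^2\ge\cdots$. By Lemma~\ref{lem:half}, $\coll(\cP)\le\theta_1\le1/2+1/\log n$. This is the first assertion.

For the second, it suffices to consider a sequence of such systems with $n\to\infty$ and $\coll(\cP)\ge1/2-o(1)$, and to show that they are $o(1)$-split. Below, ``almost all'' means all but an $o(1)$-fraction. We have $\theta_1=1/2+o(1)$ and
\[
(1-\theta_1)(\theta_1-\theta_2)\le\sum_i\theta_i(\theta_1-\theta_i)=\theta_1-\coll(\cP)=o(1),
\]
so $\theta_2=1/2+o(1)$ as well. Let $f:V^2\to\{-1,1\}$ equal $1$ precisely on $\cC_1$. There is a set $V'$ of $n-o(n)$ vertices $x$ such that $(a,x)\in\cC_1\cup\cC_2$ for almost all $a$, uniformly in $x\in V'$.

We claim that distinct $x,y$ are $(\log^8n)$-linked if, for some $i\in\{1,2\}$, at least $n/\log n$ vertices $a$ have $(a,x),(a,y)\in\cC_i$. Given $F$ and $J$, choose such an $a$ and a pair $(t,t')\in\cC_i$, with $a,t,t'$ distinct and outside $F\cup\{x,y\}$. Apply Lemma~\ref{lem:bridge} to $(a,x),(t,t')$ and then to $(t,t'),(a,y)$, each time also forbidding all vertices and triples chosen so far. The two matchings $M'$ together cover $x,a,t,t'$ and both sets $I$. The two matchings $M$ together cover the same vertices, with $y$ in place of $x$. This is the required switcher.

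Let $G$ be the graph on $V'$ whose edges are the pairs that are not $(\log^8n)$-linked. By the claim, if $xy$ is an edge then $f(a,x)=-f(a,y)$ for almost all $a$. In particular $G$ has no triangles. By Lemma~\ref{lem:half}, $G$ has at least $(1/4-o(1))n^2$ edges. By the Cauchy--Schwarz inequality, some edge $x_0y_0$ has degree sum at least $4e(G)/n\ge n-o(n)$. As $x_0$ and $y_0$ have no common neighbour, almost every $x$ is adjacent to one of them, and then $f(\cdot,x)$ almost equals $f(\cdot,x_0)$ or its negative. So there are $\chi,\psi:V\to\{-1,1\}$ with $f(a,x)=\chi(a)\psi(x)$ for almost all $(a,x)$.

Since $\cP$ is stable, $\chi(a)\psi(x)=\chi(w\circ x)\psi(w\circ a)$ for almost all $(a,x,w)$. Fix a typical $x$ and put $\tau(w)=\psi(x)\chi(w\circ x)$. Then $\chi(a)\psi(w\circ a)\tau(w)=1$ for almost all $(a,w)$. Hence almost all triples $\{a,b,w\}\in S$ satisfy
\[
\chi(a)\psi(b)\tau(w)=1
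\]
in all six orderings. Exchanging $a$ and $b$ shows that $\chi(a)\psi(a)=\chi(b)\psi(b)$ for almost all pairs, so $\chi\psi$ is almost constant. Likewise $\tau\psi$ is almost constant. Thus $\psi(a)\psi(b)\psi(w)$ takes the same value on almost all triples. Negating $\chi$ and $\psi$ if necessary, this value is $1$. So $U=\psi^{-1}(-1)$ has $o(n^2)$ odd triples. Finally, $f$ has mean $o(1)$ and almost equals $\psi(a)\psi(x)$ or its negative. So $\psi$ has mean $o(1)$, that is, $|U|=(1/2+o(1))n$. \qed

\section{Constructing non-resolvable systems}\label{sec:lower}

In this section we prove Lemma~\ref{lem:lower}. Split $V$ into sets $U$ and $W$ with $|U|=D+1$ and $|W|=D$. In any perfect matching, the number of odd triples has the same parity as $|U|$. We make the odd triples incompatible with this rule. Obstructions of this type go back to Mann~\cite{Man} for Latin squares, and related weightings are used in~\cite{BH,BCHW}.

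We need two counting results for graphs on an even number $m$ of vertices.
\begin{itemize}
\item For fixed $\gamma>0$, a $d$-regular graph with $d\ge(1/2+\gamma)m$ has at least $((1-o(1))d/e^2)^{dm/2}$ $1$-factorisations, that is, partitions into perfect matchings (Ferber, Jain and Sudakov~\cite{FJS}).
\item A graph with minimum degree at least $d\ge m/2$ has at least $((1-o(1))d/e)^m$ Hamilton cycles (Cuckler and Kahn~\cite{CK}). Each is a union of two perfect matchings, so there are at least $((1-o(1))d/e)^{m/2}$ perfect matchings.
\end{itemize}
In both cases below we combine one of $((1-o(1))D/e^2)^{D^2/2}$ $1$-factorisations with one of $((1-o(1))D/e^2)^{D^2/6}$ smaller systems, and each STS$(n)$ arises at most $n^{O(n)}$ times. As $D^2/2+D^2/6=n^2/6-O(n)$, this gives the required number of systems.

\subsection{The case $n\equiv3\pmod{12}$}

Here $D\equiv1\pmod6$ and $|U|$ is even. Take a $1$-factorisation of the complete graph on $U$, with its factors labelled by $W$. Fix distinct $a,b,c\in U$, and let $x,y,z$ be the labels of $bc,ac,ab$ respectively. Take a Steiner triple system on $W$ containing $xyz$; by symmetry, a $1/(D-2)$-fraction of all systems on $W$ do. Adding the triple $uu'w$ for every edge $uu'$ with label $w$ gives an STS$(n)$ with no odd triples. Now replace
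\[
xyz,\ xbc,\ ayc,\ abz\qquad\text{with}\qquad abc,\ ayz,\ xbz,\ xyc,
\]
which cover the same pairs. The four new triples are the only odd ones, and any two of them intersect. A perfect matching contains an even number of them, and hence none. So the system is not resolvable.

\subsection{The case $n\equiv9\pmod{12}$}

Here $D\equiv4\pmod6$ and $|U|$ is odd, so every perfect matching contains an odd triple. It suffices to build systems with fewer than $D$ odd triples. Put
\[
t=\lfloor D/5\rfloor,\qquad r=D-1-3t,\qquad s=3t-r.
\]
Then $r=2D/5+O(1)$ is divisible by $3$, and $s=D-1-2r$ is positive and odd.

\medskip\noindent\textbf{Inside $W$.}
Fix $w_0\in W$ and take any Steiner triple system on $W_0=W\setminus\{w_0\}$. Any three vertices $a,b,c\in W_0$ that do not form a triple give a configuration $abc',\,bca',\,cab'$ of three triples on six vertices. There are $(1+o(1))D^3/6$ such configurations. Each vertex is in at most $D^2$ of them, and each pair of vertices is in $O(D)$. Apply Theorem~\ref{thm:EGJ} with $\beta=1/3$, $\Delta=D^2$ and $\omega=1$, giving each configuration a private seventh vertex to avoid repeated edges. We get $(1-o(1))D/6\ge r/3$ vertex-disjoint configurations.

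In $r/3$ of them, replace the three triples with $abc,\ w_0ac',\ w_0ba',\ w_0cb'$. This leaves $bc',ca',ab'$ uncovered. The uncovered pairs in $W$ are now $r$ disjoint pairs in $W_0$, and the pairs $w_0y$ for the other $s$ vertices $y\in W_0$. Only $O(n)$ triples have been changed.

\medskip\noindent\textbf{Inside $U$.}
Fix $t$ disjoint triangles in $U$, and split their vertices into sets $U_1,U_2$ of sizes $s,r$. From the complete graph on $U$, delete these triangles and a perfect matching $M_0$ on $U\setminus U_1$ that shares no edge with them. Add a vertex $\infty$, joined once to each vertex of $U_1$ and twice to each vertex of $U_2$. The result is a $(D-1)$-regular multigraph $G$ on $D+2$ vertices.

To count its $1$-factorisations, remove for each $v\in U_2$ in turn a perfect matching containing a copy of $\infty v$. After $i<r$ steps, the graph on $U\setminus\{v\}$ is simple with minimum degree at least $D-4-i\ge D/2$. After $r$ steps, all of what remains is simple and $(D-1-r)$-regular. Each $1$-factorisation arises in at most $2^r$ ways. By the two counting results and Stirling's formula, the number of $1$-factorisations of $G$ is at least
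\[
e^{-o(n^2)}\prod_{i=0}^{r-1}\Big(\frac{D-i}e\Big)^{D/2}\cdot\Big(\frac{D-r}{e^2}\Big)^{(D-r)D/2}=\Big((1-o(1))\frac D{e^2}\Big)^{D^2/2}.
\]

\medskip\noindent\textbf{Combining the two.}
Take a $1$-factorisation of $G$ and label its factors bijectively by $W_0$, as follows. For each $v\in U_2$, give the two factors containing $\infty v$ the labels $x,y$ of an uncovered pair in $W_0$, and add the triple $vxy$. For each $v\in U_1$, give the factor containing $\infty v$ a label $y$ with $w_0y$ uncovered, and add the triple $vw_0y$. Give $M_0$ the label $w_0$. Finally add the $t$ triangles as triples, and add $uu'w$ for every edge $uu'$ inside $U$ with label $w$. Together with the triples inside $W$, these cover every pair exactly once. The number of odd triples is $t+r+s=4t<D$. This completes the proof of Lemma~\ref{lem:lower}. \qed

\section{Concluding remarks}\label{sec:concluding}

Theorem~\ref{thm:structure} allows $o(n^2)$ odd triples, whereas our examples have only $O(n)$. We expect that almost every non-resolvable system has a nonempty set $U$ with $O(n)$ odd triples. It would also be interesting to find the true rate in Theorem~\ref{thm:hanani}, where the freedom to choose the missed vertices may remove the parity obstruction.

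Lemmas~\ref{lem:resolve} and~\ref{lem:half} give a criterion for individual systems: for large $n\equiv3\pmod6$, an expander on at least $(1/2+1/\log n)n^2$ pairs forces resolvability. When all expanders are small, as in affine and projective triple systems, we show only that the system is atypical. In particular we do not settle Rosa's conjecture (see~\cite{BCHW}) that every STS$(n)$ with $n\equiv3\pmod6$ splits into at most $(n+3)/2$ matchings. Lemmas~\ref{lem:decomposition} and~\ref{lem:bridge} hold for all systems and may be useful there.

Finally, one can ask for the corresponding rates for Latin squares without an orthogonal mate, and for the designs treated in~\cite{HZ}. The pair walk has a natural analogue for Latin squares, but larger block sizes seem to need a different idea.

\end{document}
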